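\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\nnorm}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}

\title{Subspace Sketches in Schatten Norm Need Superpolynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
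\maketitle
\allowdisplaybreaks

\begin{abstract}
For fixed $p$, every $d$-dimensional subspace of $\ell_p^n$ has a summary of $\poly(d,\log n)$ bits from which the norm of each of its vectors can be estimated. We show that this fails for the Schatten $p$-norm for every $1\leq p<2$, and in particular for the nuclear norm. Specifically, a data structure which is built from $n\times n$ matrices $A_1,\dots,A_d$ and estimates $\|\sum_i x_iA_i\|_p$ for a query $x$ within a constant factor, or even within $2^{(\log d)^c}$, must occupy $d^{(\log d)^c}$ bits, already when $\log n\leq d$. Here $c>0$ depends only on $p$. The bound is unconditional and holds for arbitrary data structures. It rules out coresets of polynomial bit size and one-way protocols with polynomial communication for Schatten $p$-norm regression. We also show that, for finite $p\geq 1$, $(1+\eps)$-approximate data structures of size $\poly(d,1/\eps,\log n)$ exist if and only if $p$ is an even integer. The main tool is a factorization of the parity function into few Boolean functions, each of which is close in $L_p$ to a polynomial of much lower degree.
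\end{abstract}

\section{Introduction}
Many algorithms in randomized numerical linear algebra begin by replacing a large instance with a small summary that approximately preserves the cost of every candidate solution. For $\ell_p$-regression with $d$ unknowns the summary is a subspace embedding. Sampling by Lewis weights retains $\poly(d/\eps)$ rescaled rows of an $n\times d$ matrix and preserves the $\ell_p$-norm of every vector in its column space up to a factor of $1+\eps$~\cite{BLM89,Tal90,CP15}. Coresets, streaming algorithms and distributed protocols for regression all follow from this fact.

It is natural to ask for the same theory for the Schatten $p$-norm $\norm{\cdot}_p$, the $\ell_p$-norm of the singular values of a matrix. Li and Woodruff~\cite{LW20} showed that sketching solves low-rank approximation in this norm, and does so in input-sparsity time when $1\leq p<2$; see \cite{BCW22,KW24} for later algorithms. Their last step is the regression problem $\min_Y\norm{A-YZ^T}_p$, and they point out that dimensionality reduction for Schatten $p$-norm regression had not been studied. Their instance is special, because its minimizer is the same for every $p$. The general problem is $\min_x\norm{\sum_i x_iA_i-B}_p$, and preserving its objective means preserving the Schatten $p$-norm on a subspace of matrices.

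We study the most permissive version of this task, in which the summary may be any string of bits. It is the matrix version of the subspace sketch problem of Li, Wang and Woodruff~\cite{LWW21}.

\begin{definition}[Subspace Sketch]
Let $p\geq 1$ and $D\geq 1$. The input consists of $n\times n$ matrices $A_1,\dots,A_d$ with integer entries of absolute value at most $n$. Write $A(x)=\sum_i x_iA_i$. A \emph{$D$-approximate subspace sketch of size $s$} is a randomized map from inputs to strings of $s$ bits, together with a decoder. For each fixed $x\in\R^d$, the decoder, given only the string and $x$, must output with probability at least $2/3$ a number $Q(x)$ such that
\[
\norm{A(x)}_p\leq Q(x)\leq D\norm{A(x)}_p.
\]
The map and the decoder may share random bits for free and may take unlimited time.
\end{definition}

Two cases are well understood. If the $A_i$ are diagonal, this is the $\ell_p$ problem and $\poly(d,1/\eps,\log n)$ bits suffice for $D=1+\eps$. If $p$ is an even integer, then $\norm{A(x)}_p^p$ is a polynomial of degree $p$ in $x$ and one can store its coefficients.

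Neither method applies to the nuclear norm ($p=1$), which is the case of greatest interest in applications. Storing a quadratic form loses a factor of $\sqrt d$ even on diagonal matrices. There are also no coordinates to sample, because the singular vectors of $A(x)$ move with $x$. Naor, Pisier and Schechtman~\cite{NPS20} noted the latter difficulty and asked whether every $d$-dimensional space of matrices embeds, with constant distortion in the nuclear norm, into matrices of size $\poly(d)$. A sketch of polynomial size is a weaker requirement than such an embedding. To our knowledge, it had not been ruled out for any finite $p$.

\paragraph{Our Contributions} We show that the nuclear norm has no sketch of polynomial size for any constant approximation factor.

\begin{theorem}[informal, combination of Theorems~\ref{thm:p<2} and~\ref{thm:p>2}]\label{thm:intro}
Let $1\leq p<\infty$. There is a constant $c>0$, depending only on $p$, such that the following hold.
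\begin{enumerate}
\item If $p<2$, a $2^{(\log d)^c}$-approximate subspace sketch needs $d^{(\log d)^c}$ bits, even when $\log n\leq d$.
\item There are $(1+\eps)$-approximate subspace sketches of size $\poly(d,1/\eps,\log n)$ if and only if $p$ is an even integer. For every other $p$, the size must be at least $2^{cd}$ when $\eps=d^{-2p-2}$.
\end{enumerate}
\end{theorem}

Thus, in exactly the range $1\leq p<2$ where the algorithm of \cite{LW20} runs in input-sparsity time, no general-purpose subspace summary exists. In Section~\ref{sec:applications} we deduce the same lower bound for the one-way communication needed to find an approximate solution to Schatten $p$-norm regression. A negative answer to the question of \cite{NPS20} follows as a by-product. In Section~\ref{sec:generalization} we extend the bound to robust loss functions of the singular values.

Earlier lower bounds are of three kinds. Those of \cite{LWW21} apply to arbitrary data structures, but they concern diagonal matrices and are therefore polynomial for fixed $p$. Lower bounds for streaming or linearly sketching the Schatten norm of one matrix~\cite{LW16,Yan26} restrict how the summary is computed; in our model a single matrix is summarized by a single number. Finally, \cite{NPS20,RV20} bound the size of the target of an embedding. The closest of these results is due to Regev and Vidick~\cite{RV20}, who show that distortion $1+1/\poly(d)$ can force matrices of exponential size. Such a bound does not limit general data structures, and indeed their hard instance has a very short description.

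Our result does not determine the optimal size. For $p<2$ and constant $D$ it lies between our quasi-polynomial bound and the exponential cost of tabulating the norm on a net. For $p>2$ not an even integer, we do not know whether polynomial size is possible for constant $D$. The constant $c$ given by the proof of the first part is very small.

\paragraph{Technical Overview.} We describe the proof for $p=1$. The plan is to hide an arbitrary table $b$ of bits in the matrices, so that the norm at a query $v_a$ reveals the entry $b(a)$.

Suppose that $U_1(a),\dots,U_T(a)$ are orthogonal matrices whose product is the identity if $b(a)=0$ and a permutation without fixed points if $b(a)=1$. Place them along a cycle to form a block matrix $W(a)$. The nuclear norm of $I-W(a)$ then differs between the two cases by a factor of $1+\Theta(1/T^2)$. The block matrix is a cyclic form of Feynman's clock~\cite{Fey86}, and the sensitivity of non-even Schatten norms to cycle structure also underlies the streaming bounds of~\cite{LW16}. A suitable product comes from catalytic computation~\cite{BCK+14}. We use a variant of the programs of Potechin~\cite{Pot17} and Cook and Mertz~\cite{CM24}, in which $a$ is accessed only by adding strings to a register. Each such addition is a product of $N$ commuting bit flips, that is, a parity function applied to $N$ commuting matrices. This already gives the second part of Theorem~\ref{thm:intro}.

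A constant gap requires a tensor power of order $T^2$, which multiplies the degree in $a$ by $T^2$. The dimension $d$ is the number of monomials, so we must first reduce the degree substantially. Parity itself has no approximation of lower degree. We show, however, that it is the product of \emph{two} Boolean functions, each of which is close in $L_1$ to a polynomial of degree $o(N)$. The factors can be placed on different edges of the cycle. There each can be replaced by its approximation at an additive cost in norm, so the approximations, which are very large on rare inputs, are never multiplied together.

The factorization is equivalent to the existence of a Boolean function that is close both to the span of the monomials of degree $o(N)$ and to the span of those of degree $(1-o(1))N$. In $L_2$ these spaces are orthogonal. In $L_p$ with $p<2$, we show that a function of the Hamming weight modulo $4$ is close to degrees below $(\frac12-c)N$ and to degrees above $(\frac12+c)N$. This is related to the non-rigidity of the Walsh--Hadamard matrix~\cite{AW17} and especially to its $L_p$ version by Malykhin~\cite{Mal22}. Our proof uses complex analysis in the style of Eskenazis and Ivanisvili~\cite{EI20}. We then observe that composition and multiplication by parity act on these two degree fractions as AND and NOT act on probabilities. Amplification in the manner of Moore and Shannon~\cite{MS56} therefore drives the fractions to $0$ and $1$.

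\section{Preliminaries}

\paragraph{Notation} Logarithms are to base $2$, and constants may depend on $p$. For an $n\times n$ matrix $A$ we write $\nnorm{A}=n^{-1/p}\norm{A}_p$ for the normalized Schatten norm. Recall that $\norm{A\otimes B}_p=\norm{A}_p\norm{B}_p$.

A function on $\{-1,1\}^m$ is identified with its multilinear expansion $f(z)=\sum_I\hat f(I)\prod_{k\in I}z_k$, and $\norm{f}=(\E|f|^p)^{1/p}$ is its $L_p$-norm under the uniform distribution. It is \emph{Boolean} if it takes values in $\{-1,1\}$ and \emph{balanced} if $\E f=0$. The parity function is $\chi_m(z)=z_1\cdots z_m$. For real $j$, let $\cP_{\leq j}$ be the span of the monomials of degree at most $j$, and define $\cP_{\geq j}$ and $\cP_{>j}$ likewise. Let $\err_j(f)$ be the $L_p$-distance from $f$ to $\cP_{\leq j}$. Multiplication by $\chi_m$ is an isometry which exchanges $\cP_{\leq j}$ and $\cP_{\geq m-j}$.

If $P$ is multilinear in $m$ variables and $h$ is a real function of $N$ variables, then $P\circ h$ denotes the function $P(h(z^1),\dots,h(z^m))$ of $m$ disjoint blocks $z^1,\dots,z^m$ of $N$ variables each.

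\paragraph{Toolkit} We use two standard facts and two calculations about cycles.

\begin{lemma}[Indexing]\label{lem:index}
Suppose that every $b\in\{0,1\}^M$ is encoded in $s$ bits, using shared randomness, so that each fixed entry of $b$ can be recovered with probability at least $2/3$. Then $s\geq M/16$.
\end{lemma}
\begin{proof}
Take $b$ uniformly random and condition on the shared randomness. By Fano's inequality, the encoding has conditional mutual information at least $1-H(1/3)>1/16$ with each entry, where $H$ is the binary entropy. The entries are independent, so these quantities sum to at most $s$.
\end{proof}

\begin{lemma}[Bernstein's Inequality]\label{lem:bernstein}
Let $Q$ be a complex polynomial of degree at most $j$ with $|Q|\leq B$ on an ellipse with semi-axes $a_1>a_2>0$. On a larger confocal ellipse with semi-axes $a_1',a_2'$ it holds that
$|Q|\leq B\big(\frac{a_1'+a_2'}{a_1+a_2}\big)^j$.
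\end{lemma}
\begin{proof}
We may assume that the foci are $\pm e$ with $e>0$. The map $w\mapsto \frac e2(w+1/w)$ sends the circles of radii $(a_1+a_2)/e$ and $(a_1'+a_2')/e$ onto the two ellipses. Apply the maximum principle to $w^{-\deg Q}Q(\frac e2(w+1/w))$ outside the first circle.
\end{proof}

For an integer $T\geq2$ define
\[
\nu(T)=\Big(\frac1T\sum_{k=0}^{T-1}\big|1-e^{2\pi \ii k/T}\big|^p\Big)^{1/p}\in(0,2].
\]

\begin{lemma}\label{lem:cycle}
Suppose that $p\geq 1$ is not an even integer. Then $\nu(T)$ has a positive limit as $T\to\infty$. There is $c_p\in(0,1]$ such that for all sufficiently large $T$ and all integers $\ell\geq 2$,
\[
|\nu(\ell T)-\nu(T)|\geq c_pT^{-1-p}.
\]
If $p<2$, the difference $\nu(\ell T)-\nu(T)$ is positive.
\end{lemma}
\begin{proof}
By the beta integral~\cite[\S5.12]{DLMF} and the reflection formula, the $k$-th Fourier coefficient of $|1-e^{\ii\theta}|^p$ is
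\[
\gamma_k=\frac{(-1)^k\,\Gamma(p+1)}{\Gamma(1+\frac p2+k)\Gamma(1+\frac p2-k)}
=-\frac{\Gamma(p+1)\sin(\pi p/2)}{\pi}\cdot\frac{\Gamma(k-\frac p2)}{\Gamma(k+1+\frac p2)}.
\]
The last ratio is $(1+o(1))k^{-1-p}$ as $k\to\infty$, so the Fourier series converges absolutely. Averaging it over the $T$-th roots of unity gives $\nu(T)^p=\gamma_0+2\sum_{k\geq1}\gamma_{kT}$. Hence
\[
\nu(T)=\gamma_0^{1/p}-(\lambda+o(1))T^{-1-p},
\]
where $\lambda\neq0$ has the sign of $\sin(\pi p/2)$. The claims follow because $\ell^{-1-p}\leq 1/4$.
\end{proof}

For square matrices $U_1,\dots,U_T$ of the same size, let $W(U_1,\dots,U_T)$ be the $T\times T$ block matrix with $U_k$ in position $(k+1,k)$, indices being taken modulo $T$, and zeros elsewhere.

\begin{lemma}\label{lem:clock}
Let $T\geq 2$. Suppose that $U_1,\dots,U_T$ are orthogonal and that $U_T\cdots U_1$ is a permutation matrix all of whose cycles have length $\ell\geq1$. Then $\nnorm{I-W(U_1,\dots,U_T)}=\nu(\ell T)$.
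\end{lemma}
\begin{proof}
Conjugation by $\diag(I,U_1,U_2U_1,\dots,U_{T-1}\cdots U_1)$ turns the block matrix into $W(I,\dots,I,U_T\cdots U_1)$. This is a permutation matrix all of whose cycles have length $\ell T$. It is normal, and its eigenvalues are the $\ell T$-th roots of unity with equal multiplicities.
\end{proof}

\begin{algorithm}[!t]
\caption{Reversible lookup of the entry $b(a)$, where $a=(a^1,\dots,a^q)$}\label{alg:lookup}
\begin{algorithmic}[1]
\FOR{$\tau=0,\dots,\ell-1$}
  \STATE $\rho\gets \rho-\sum_{u\in(\{0,1\}^N)^q}b(u)\prod_{i=1}^qR_i[y+e(u^i)]$ \label{line:table}
  \FOR{$i=1,\dots,q$}
    \STATE $y\gets y+e(a^i)$ \label{line:shift1}
    \STATE $R_i[y]\gets R_i[y]+1$ \label{line:inc}
    \STATE $y\gets y+e(a^i)$ \label{line:shift2}
  \ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

\section{Case $p<2$}
The hard instances are built from Algorithm~\ref{alg:lookup}. In this section we analyze that program, factor the parity function, and combine the two. Throughout, $p\in[1,2)$ is fixed.

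Let $\ell$ be a prime, $q=\ell-1$ and $N\geq1$. An \emph{address} is a tuple $a=(a^1,\dots,a^q)$ with $a^i\in\{0,1\}^N$, and a \emph{table} $b$ assigns a bit to each of the $2^{qN}$ addresses. Let $V=\F_2^{2N}$, with basis vectors $e_{k,0},e_{k,1}$ for $1\leq k\leq N$. For $u\in\{0,1\}^N$ put $e(u)=\sum_k e_{k,u_k}$; this map is injective. The program has a register $y\in V$, arrays $R_1,\dots,R_q\in\F_\ell^V$ and an accumulator $\rho\in\F_\ell$. Its set of states $\Omega$ therefore has size
\begin{equation}\label{eqn:omega}
|\Omega|=4^N\ell^{\,q4^N+1}.
\end{equation}
Each instruction is a permutation of $\Omega$, which we identify with its permutation matrix. Only the \emph{shifts} in Lines~\ref{line:shift1} and~\ref{line:shift2} depend on $a$.

\begin{lemma}\label{lem:program}
From every initial state, Algorithm~\ref{alg:lookup} adds $b(a)$ to $\rho$ and restores all other registers. It is thus the identity if $b(a)=0$, and all of its cycles have length $\ell$ if $b(a)=1$.
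\end{lemma}
\begin{proof}
Lines~\ref{line:shift1}--\ref{line:shift2} restore $y$ and add $1$ to $R_i[y+e(a^i)]$, so the arrays are restored after $\ell$ rounds. In terms of the initial state, the amount subtracted from $\rho$ in round $\tau$ is
\[
\sum_u b(u)\prod_{i=1}^q\left(R_i[y+e(u^i)]+\tau\cdot\mathbf{1}_{\{u^i=a^i\}}\right).
\]
This is a polynomial in $\tau$ of degree at most $q$, and its coefficient of $\tau^q$ is $b(a)$. Finally, $\sum_{\tau\in\F_\ell}\tau^k$ equals $0$ for $0\leq k<q$ and $-1$ for $k=q$.
\end{proof}

We now turn to the parity function.

\begin{definition}[Attainable Pair]
A pair $(\alpha,\beta)\in[0,1]^2$ is \emph{attainable} if there is a sequence of Boolean functions, on $m\to\infty$ variables, whose $L_p$-distances to $\cP_{\leq(\alpha+o(1))m}$ and to $\cP_{\geq(\beta-o(1))m}$ both tend to $0$.
\end{definition}

The set of attainable pairs is closed, by a diagonal argument. The functions may be taken to be balanced, by multiplying each by a new variable. The next lemma is the step that fails for $p\geq2$.

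\begin{lemma}\label{lem:seed}
The pair $(1-\mu,\mu)$ is attainable for some $\mu\in(1/2,1)$.
\end{lemma}
\begin{proof}
Put $\gamma=p(2-p)/6\in(0,1/6]$ and $\kappa=(1-\gamma)^{-1/2}>1$, and fix $\mu\in(1/2,\kappa/2)$. Let
\[
G(z)=\prod_{k=1}^m\frac{1+\ii z_k}{\sqrt2}.
\]
We first show, allowing complex coefficients, that $G$ is exponentially close to $\cP_{>\mu m}$. By duality, the distance is the maximum of $|\E[hG]|$ over $h\in\cP_{\leq\mu m}$ in the unit ball of the dual space of $L_p$. Fix such an $h$ and define
\[
Q(w)=\E\Big[h(z)\prod_k(1+wz_k)\Big]=\sum_I\hat h(I)w^{|I|}.
\]
Then $\deg Q\leq\mu m$ and $\E[hG]=2^{-m/2}Q(\ii)$. H\"older's inequality gives $|Q(w)|\leq\varphi(w)^m$, where $\varphi(w)^p=\frac12(|1+w|^p+|1-w|^p)$.

Write $w=x+\ii y$, $J=1+|w|^2$ and $v=2x/J\in[-1,1]$, so that $|1\pm w|^2=J(1\pm v)$. All the coefficients $\binom{p/2}{2k}$ with $k\geq1$ are negative, whence
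\[
\frac{(1+v)^{p/2}+(1-v)^{p/2}}2\leq1-\frac{p(2-p)}8v^2.
\]
Raising a number in $[0,1]$ to the power $2/p$ does not increase it. Hence, when $J\leq3$,
\[
\varphi(w)^2\leq J-\frac{p(2-p)x^2}{2J}\leq1+(1-\gamma)x^2+y^2.
\]
For $0<r<1$ it follows that $|Q|\leq(1+r^2)^{m/2}$ on the ellipse $(1-\gamma)x^2+y^2=r^2$, on which $J\leq 1+6/5$. This ellipse has semi-axes $\kappa r$ and $r$. The confocal ellipse through $\ii$ has semi-axes $\sqrt{1+(\kappa^2-1)r^2}$ and $1$. Lemma~\ref{lem:bernstein} now gives $|\E[hG]|\leq e^{m\Psi(r)}$, where
\[
\Psi(r)=\frac12\ln\frac{1+r^2}2+\mu\ln\frac{1+\sqrt{1+(\kappa^2-1)r^2}}{(\kappa+1)r}.
\]
Since $\Psi(1)=0$ and $\Psi'(1)=1/2-\mu/\kappa>0$, we have $\Psi(r)<0$ for some $r<1$. This proves the claim.

The identity $G=\ii^m\chi_m\overline G$ shows that $G$ is also exponentially close to $\cP_{\leq(1-\mu)m}$. For even $m$ the values of $G$ lie in $\{\pm1,\pm\ii\}$, so $\operatorname{Re}((1+\ii)G)$ is Boolean. Applying the same operation to the two approximations completes the proof.
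\end{proof}

Approximations can be substituted into a multilinear polynomial with an error that depends on its $L_p$-norm and not on its largest value.

\begin{lemma}\label{lem:subst}
Let $P$ be multilinear in $m$ variables, let $h$ be Boolean and balanced, and let $\norm{g-h}\leq\eta$. Then $\norm{P\circ h}=\norm{P}$ and
\[
\norm{P\circ g-P\circ h}\leq\left((1+\eta)^m-1\right)\norm{P}.
\]
\end{lemma}
\begin{proof}
The values $h(z^1),\dots,h(z^m)$ are independent uniform signs, which gives the equality. Let $\partial_IP$ be the derivative of $P$ in the variables indexed by $I$. It does not depend on those variables, and $\norm{\partial_IP}\leq\norm P$ because it is a signed average of translates of $P$. By Taylor's formula,
\[
P\circ g-P\circ h=\sum_{I\neq\emptyset}\left((\partial_IP)\circ h\right)\prod_{k\in I}(g-h)(z^k).
\]
The factors in the $I$-th term depend on disjoint blocks, so its norm is at most $\eta^{|I|}\norm P$.
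\end{proof}

\begin{lemma}\label{lem:amplify}
The pair $(0,1)$ is attainable.
\end{lemma}
\begin{proof}
Let $(\alpha,\beta)$ and $(\alpha',\beta')$ be attainable. Multiplication by parity shows that $(1-\beta,1-\alpha)$ is attainable. We claim that so is $(\alpha\alpha',\beta\beta')$.

Let $F$ be a member of the first sequence, on $m$ variables. Choose a balanced member $h$ of the second sequence, on at least $m$ variables, whose two approximation errors are at most $1/m^2$. If $P$ and $g$ are approximations of $F$ and $h$, then Lemma~\ref{lem:subst} gives
\[
\norm{F\circ h-P\circ g}\leq\norm{F-P}+\left((1+m^{-2})^m-1\right)\norm P\to0.
\]
If $P\in\cP_{\leq j}$ and $g\in\cP_{\leq j'}$, then $P\circ g\in\cP_{\leq jj'}$. Because the blocks are disjoint, the same holds with $\geq$ in place of $\leq$. This proves the claim.

By Lemma~\ref{lem:seed} there is an attainable pair with $0<\alpha<\beta<1$. The two rules show that
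\[
\left((1-\beta^k)^{K},\,(1-\alpha^k)^{K}\right)
\]
is attainable for all positive integers $k$ and $K$. Take $K=\lceil(\alpha\beta)^{-k/2}\rceil$ and let $k\to\infty$. Then $K\beta^k\to\infty$ and $K\alpha^k\to0$, so these pairs converge to $(0,1)$.
\end{proof}

Lemma~\ref{lem:amplify} saves an arbitrarily large constant factor in the degree. To save a polynomial factor we shall compose fixed functions many times, and the following lemma keeps the error from growing with the depth.

\begin{lemma}\label{lem:robust}
Let $0<\eta\leq1/4$ and $j>0$. Suppose that $h$ is Boolean and balanced and that $\err_{sj}(h)\leq\eta^s$ for all integers $s\geq1$. If $P$ is multilinear in $m$ variables and has degree at most $k$, then for every $S\geq0$,
\[
\err_{(k+S)j}(P\circ h)\leq2^{-S}e^{9\eta m}\norm P.
\]
\end{lemma}
\begin{proof}
Let $g_s$ be a best approximation to $h$ in $\cP_{\leq sj}$ and put $\Delta_s=g_{s+1}-g_s$. Then $h=g_1+\sum_{s\geq1}\Delta_s$ is a finite sum, $\deg\Delta_s\leq(s+1)j$ and $\norm{\Delta_s}\leq2\eta^s$. Expand
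\[
P\circ h=\sum_{|I|\leq k}\ \sum_{(s_i)_{i\in I}}\left((\partial_IP)\circ g_1\right)\prod_{i\in I}\Delta_{s_i}(z^i).
\]
A term has degree at most $(k-|I|)j+\sum_i(s_i+1)j=(k+\sum_is_i)j$. By independence and Lemma~\ref{lem:subst}, its norm is at most $(1+\eta)^m\norm P\prod_i2\eta^{s_i}$. Discard the terms with $\sum_is_i>S$. For each of them $2^{-S}\prod_i2^{s_i}\geq1$, so their norms sum to at most
\[
2^{-S}(1+\eta)^m\norm P\Big(1+2\sum_{s\geq1}(2\eta)^s\Big)^m\leq2^{-S}(1+\eta)^m(1+8\eta)^m\norm P.\qedhere
\]
\end{proof}

\begin{lemma}[Factorization of Parity]\label{lem:factor}
There is an integer $m\geq2$, depending only on $p$, with the following property. For every $r\geq0$ and $N=m^r$, the function $\chi_N$ is a product of $2^r$ Boolean functions $f$, each of which satisfies
\[
\err_{s2^{-13r}N}(f)\leq2^{-s}\qquad\text{for all integers }s\geq1.
\]
\end{lemma}
\begin{proof}
Put $\xi=2^{-14}$ and $\eta=\xi/30$. Let $F$ be a member, on $m-2$ variables, of a sequence that attains $(0,1)$, and define
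\[
F_0=z_{m-1}F,\qquad F_1=z_m\chi_{m-2}F.
\]
Both are Boolean and balanced, and $F_0F_1=\chi_m$. By going far enough along the sequence we can ensure that
\begin{equation}\label{eqn:base}
\err_{\xi m}(F_0),\ \err_{\xi m}(F_1)\leq\tfrac12\eta^{1/\xi}\qquad\text{and}\qquad2^{-\xi m/2}\leq\eta/4.
\end{equation}

The only factor at level $0$ is $z_1$. The factors at level $r+1$ are $F_0\circ h$ and $F_1\circ h$, where $h$ ranges over the factors at level $r$. All of them are Boolean and balanced. By induction, their product is
\[
\prod_h(\chi_m\circ h)=\chi_m\circ\prod_hh=\chi_{m^{r+1}}.
\]

Let $j_r=(2\xi m)^r=2^{-13r}m^r$. We prove by induction that every factor $h$ at level $r$ satisfies $\err_{sj_r}(h)\leq\eta^s$ for all $s\geq1$. At level $0$ the error is zero. For the inductive step we apply Lemma~\ref{lem:robust} with $k=S=s\xi m$, so that $(k+S)j_r=sj_{r+1}$. Since $e^{9\eta m}\leq2^{\xi m/2}$, it follows from \eqref{eqn:base} that every $P$ of degree at most $s\xi m$ satisfies
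\[
\err_{sj_{r+1}}(P\circ h)\leq2^{-s\xi m/2}\norm P\leq(\eta/4)^s\norm P.
\]
If $s\geq1/\xi$, take $P=F_i$. Otherwise take $P$ to be a best approximation to $F_i$ in $\cP_{\leq\xi m}$. Then $\norm P\leq2$ and $\norm{F_i\circ h-P\circ h}=\norm{F_i-P}\leq\eta^s/2$. In both cases $\err_{sj_{r+1}}(F_i\circ h)\leq\eta^s$.
\end{proof}

We can now construct the hard instances.

\begin{lemma}\label{lem:hard}
There is $c_0>0$ such that for every sufficiently large $d$ the following holds, with $\Lambda=2^{(\log d)^{c_0}}$. There exist an integer $n\leq2^d$, a number $\theta\geq1$, a set of $M\geq d^{(\log d)^{c_0}}$ addresses and, for each address $a$, a vector $v_a\in\{0,1\}^d$ with first coordinate $1$, with this property. For every table $b$ there are $n\times n$ matrices $A_1,\dots,A_d$, with integer entries of absolute value at most $n$, such that
\[
\norm{A(v_a)}_p\leq\theta\ \text{ if }b(a)=0,\qquad\norm{A(v_a)}_p\geq\Lambda\theta\ \text{ if }b(a)=1.
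\]
\end{lemma}
\begin{proof}
Let $m$ be as in Lemma~\ref{lem:factor}. Choose the largest $r$ for which $N=m^r$ satisfies $8^N\leq d$, and choose a prime $\ell\in[2^r,2^{r+1}]$. We use the addresses and the program defined above for these $N$ and $\ell$. All estimates below are for sufficiently large $r$.

\emph{Factoring the shifts.} Let $X_{k,0}$ and $X_{k,1}$ be the permutation matrices of $y\gets y+e_{k,0}$ and $y\gets y+e_{k,1}$. For $u\in\{0,1\}^N$ and a multilinear $f$, write
\[
f(X_u)=f(X_{1,u_1},\dots,X_{N,u_N}).
\]
The $N$ arguments are commuting symmetric involutions, and the product of any non-empty subset of them has trace zero. Their joint eigenvalues are therefore uniformly distributed over $\{-1,1\}^N$. It follows that $f(X_u)$ is orthogonal when $f$ is Boolean, and that in general
\begin{equation}\label{eqn:transfer}
\nnorm{f(X_u)}=\norm f.
\end{equation}
The shift by $e(a^i)$ is the matrix $\chi_N(X_{a^i})$. Replace it by the $2^r$ matrices $f(X_{a^i})$, where $f$ ranges over the factors in Lemma~\ref{lem:factor}. The program becomes a sequence of orthogonal matrices $U_1(a),\dots,U_T(a)$ with the same product, where
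\[
T=\ell\left(1+q(2^{r+1}+1)\right),\qquad8^r\leq T\leq12\cdot8^r.
\]
Let $W(a)=W(U_1(a),\dots,U_T(a))$ and $\delta=c_pT^{-3}$. By Lemmata~\ref{lem:program}, \ref{lem:clock} and~\ref{lem:cycle}, the norm $\nnorm{I-W(a)}$ equals $\nu(T)$ if $b(a)=0$ and is at least $\nu(T)+\delta$ if $b(a)=1$.

\emph{Lowering the degree.} Apply Lemma~\ref{lem:factor} with $s=10r$ and round the coefficients of the approximations to multiples of $4^{-N}$. For each factor $f$ we obtain a polynomial $\tilde f$ with
\[
\deg\tilde f\leq j:=10r\,2^{-13r}N,\qquad\|f-\tilde f\|\leq2^{-10r}+2^{-N}\leq\delta/4.
\]
Form $\tilde W(a)$ from $W(a)$ by replacing each $f$ with $\tilde f$, and put $L(a)=I-\tilde W(a)$. The matrix $W(a)-\tilde W(a)$ has at most one non-zero block in each block row and each block column, so its singular values are those of its blocks. By \eqref{eqn:transfer}, $\nnorm{W(a)-\tilde W(a)}\leq\delta/4$. Hence
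\begin{equation}\label{eqn:gap}
\nnorm{L(a)}\leq\nu(T)+\tfrac14\delta\ \text{ if }b(a)=0,\qquad
\nnorm{L(a)}\geq\nu(T)+\tfrac34\delta\ \text{ if }b(a)=1.
\end{equation}
The ratio of these two bounds is at least $1+\delta/6$. Since $X_{k,u_k}=(1-u_k)X_{k,0}+u_kX_{k,1}$, the entries of $L(a)$ are polynomials of degree at most $j$ in the $qN$ bits of $a$.

\emph{Amplifying the gap.} Let $t=T^4$ and $B(a)=(4^NL(a))^{\otimes t}$. This matrix has size $n=(T|\Omega|)^t$. By \eqref{eqn:omega}, $\log n\leq2^{O(r)}4^N\leq8^N\leq d$. Put
\[
\theta=n^{1/p}\left(4^N(\nu(T)+\delta/4)\right)^t\geq1.
\]
By \eqref{eqn:gap}, $\norm{B(a)}_p\leq\theta$ if $b(a)=0$, while if $b(a)=1$ then
\[
\norm{B(a)}_p\geq(1+\delta/6)^t\theta\geq2^{c_pT/6}\theta\geq2^{2^r}\theta.
\]

\emph{Linearizing.} Expand $B(a)=\sum_{|I|\leq jt}A_I\prod_{k\in I}a_k$ as a multilinear polynomial in the bits of $a$. The logarithm of the number of monomials is at most
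\[
jt\log(qN+1)=O\left(r\,2^{-13r}N\cdot2^{12r}\cdot r\right)\leq N.
\]
There are thus at most $d$ monomials. Let $A_1,\dots,A_d$ list the coefficients $A_I$ and let $v_a$ list the values of the monomials, starting with $I=\emptyset$ and padding with zeros. Then $A(v_a)=B(a)$, and $n$, $\theta$ and $v_a$ do not depend on $b$.

Each non-zero entry of $\tilde f(X_u)$ is a coefficient of $\tilde f$ and so has absolute value at most $\|\tilde f\|\leq2$. Hence $B(a)$ has integer entries of absolute value at most $(2\cdot4^N)^t$. By M\"obius inversion, $A_I$ is a signed sum of $2^{|I|}$ values of $B$. Its entries are therefore integers of absolute value at most $(2^{j+1}4^N)^t\leq n$.

Finally, $\log d<3mN$ by the choice of $r$, so $M=2^{qN}\geq d^{(2^r-1)/(3m)}$. With $c_0=1/(2\log m)$ we have $2^r=N^{2c_0}\geq((\log d)/(3m))^{2c_0}$. For large $d$ this gives $M\geq d^{(\log d)^{c_0}}$ and $2^{2^r}\geq\Lambda$.
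\end{proof}

The main theorem now follows.

\begin{theorem}\label{thm:p<2}
Let $p\in[1,2)$. There is $c>0$ such that for every sufficiently large $d$ there is $n\leq2^d$ for which every $2^{(\log d)^c}$-approximate subspace sketch of $d$ matrices of size $n\times n$ in the Schatten $p$-norm has size at least $d^{(\log d)^c}$.
\end{theorem}
\begin{proof}
Take $c=c_0/2$ and $D=2^{(\log d)^c}<\Lambda$. Encode a table $b$ by a sketch of the matrices in Lemma~\ref{lem:hard}. With probability at least $2/3$, the answer $Q(v_a)$ is at most $D\theta$ if $b(a)=0$ and at least $\Lambda\theta$ if $b(a)=1$. By Lemma~\ref{lem:index} the size is at least $M/16\geq d^{(\log d)^c}$.
\end{proof}

\begin{remark}
All the matrices $f(X_u)$ commute, and a commuting family of symmetric matrices can be sketched by Lewis weights. The lower bound is possible because Lines~\ref{line:table} and~\ref{line:inc} of the program do not commute with the shifts.
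\end{remark}

\section{Case $p>2$}
Lemma~\ref{lem:seed} is false when $p>2$, but Algorithm~\ref{alg:lookup} can be used without factoring the shifts. This gives a lower bound for $(1+\eps)$-approximation. The argument applies equally to $p<2$, so we state it for all $p$.

\begin{theorem}\label{thm:p>2}
Let $1\leq p<\infty$.
\begin{enumerate}
\item If $p$ is an even integer, there is an exact subspace sketch of size $O(d^p\log (2n))$.
\item Otherwise there are $c,K_0>0$ such that the following holds whenever $K=\eps^{-1/(2p+2)}$ satisfies $K_0\leq K\leq d$. For some $n=2^{O(d^2)}$, every $(1+\eps)$-approximate subspace sketch has size at least $(2d/K)^{cK}$, even for matrices with entries in $\{-1,0,1\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For even $p$, store the at most $d^p$ coefficients of the form $\tr((A(x)^TA(x))^{p/2})$. They are integers of absolute value $O(n^{2p})$.

Suppose that $p$ is not an even integer, and let $c_1\leq1/8$ be a small positive constant. Choose a prime $\ell\in[c_1K/2,c_1K]$, put $q=\ell-1$, and let $N$ be the largest integer with $q2^N+1\leq d$. Then
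\[
2^N>\frac{d-1}{2q}\geq\frac d{2\ell}\geq\frac{4d}K.
\]
Let $W(a)$ be the block matrix of the $T=\ell(1+3q)\leq3c_1^2K^2$ instructions of Algorithm~\ref{alg:lookup}. Each block depends on at most one of the strings $a^i$. Hence
\[
I-W(a)=A_0+\sum_{i=1}^qA_{i,a^i}
\]
for $q2^N+1\leq d$ matrices $A_0$ and $A_{i,u}$ that depend only on $b$ and have entries in $\{-1,0,1\}$. Their size $n=T|\Omega|$ satisfies $\log n=O(q4^N\log\ell)=O(d^2)$.

By Lemmata~\ref{lem:program} and~\ref{lem:clock}, $\nnorm{I-W(a)}$ equals $\nu(T)$ or $\nu(\ell T)$ according to the value of $b(a)$. Take $c_1$ small enough and then $K_0$ large enough. By Lemma~\ref{lem:cycle}, the ratio of the larger value to the smaller is at least
\[
1+\tfrac12c_pT^{-1-p}\geq1+\tfrac12c_p(3c_1^2)^{-1-p}\eps>1+\eps.
\]
A sketch thus reveals each entry of $b$ with probability at least $2/3$. We also have $q\geq\max\{4,c_1K/4\}$, so Lemma~\ref{lem:index} shows that the size is at least $2^{qN}/16\geq(2d/K)^q\geq(2d/K)^{c_1K/4}$.
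\end{proof}

Fixing a small $\eps$ and letting $d$ grow excludes every bound of the form $\poly(d,1/\eps,\log n)$. Taking $K=d$ gives the bound $2^{cd}$. This completes the proof of Theorem~\ref{thm:intro}.

\section{Applications}\label{sec:applications}
In this section and the next, $p\in[1,2)$, $d$ is sufficiently large, and $c=c_0/2$ and $D=2^{(\log d)^c}$ are as in Theorem~\ref{thm:p<2}. In particular $\Lambda\geq32D^2$. We use the instances of Lemma~\ref{lem:hard}, which satisfy $\norm{A_i}_p\leq n^3$.

\paragraph{Regression.} Suppose that Alice holds $A_1,\dots,A_d$ and Bob holds $C\in\R^{d\times d}$ and $g\in\R^d$. They wish to solve the Schatten $p$-norm regression problem
\begin{equation}\label{eqn:regression}
\min_{x\in\R^d}\norm{\begin{pmatrix}A(x)&0\\0&\diag(Cx-g)\end{pmatrix}}_p.
\end{equation}
If Alice's matrices are diagonal, a Lewis weight sample of $\poly(d,\log n)$ bits lets Bob find a $2$-approximate solution. For general matrices no message of that size suffices.

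\begin{theorem}
Suppose that Alice sends one message, after which Bob outputs a $D$-approximate minimizer of \eqref{eqn:regression} with probability at least $2/3$. Then the message must have at least $d^{(\log d)^c}$ bits, even when $\log n\leq d$.
\end{theorem}
\begin{proof}
To learn $b(a)$, Bob sets $v=v_a$, $\tau=4D\theta$ and $w=dn^3$, and chooses $C$ and $g$ so that
\[
Cx-g=\left(\tau(x_1-1),\ w(x_2-x_1v_2),\ \dots,\ w(x_d-x_1v_d)\right).
\]
Let $x$ be a $D$-approximate minimizer. If $b(a)=0$, the point $v$ has cost at most $\theta$. Thus $\tau|x_1-1|\leq D\theta$ and $x_1\geq3/4$.

If $b(a)=1$, we compare with the point $0$, which has cost $\tau$. This gives $\norm{A(x)}_p\leq D\tau$ and $|x_i-x_1v_i|\leq D\tau/w$ for all $i$. Therefore
\[
|x_1|\Lambda\theta\leq\norm{A(x_1v)}_p\leq D\tau+\frac{D\tau}w\sum_i\norm{A_i}_p\leq8D^2\theta,
\]
so $|x_1|\leq1/4$. Bob can read $b(a)$ from $x_1$, and Lemma~\ref{lem:index} applies.
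\end{proof}

The same bound follows for the memory of a one-pass algorithm that receives the diagonal blocks of a regression problem one at a time. This is the matrix analogue of the row-arrival model for $\ell_p$-regression.

\paragraph{Subspace embeddings.} A linear map $\Phi$ has distortion at most $D$ on a space of matrices if, after scaling, $\norm A_p\leq\norm{\Phi(A)}_p\leq D\norm A_p$ on that space.

\begin{theorem}
There is a space of real matrices, of dimension at most $d$, such that every linear map from it into the real or complex $n'\times n'$ matrices with distortion at most $D$ has $n'\geq d^{(\log d)^c}$.
\end{theorem}
\begin{proof}
Suppose that, for some $n'$, the span of $A_1,\dots,A_d$ admits such a map $\Phi$ for every table $b$. The entries of $\Phi(A_i)$ have modulus at most $Dn^3$. Round their real and imaginary parts to the nearest multiple of $1/(dn'^2)$. This changes each $\Phi(A(v_a))$ by at most $1\leq\theta$ in norm. Since $D+1<\Lambda-1$, the rounded matrices determine $b$. They are described by $O(dn'^2(d+\log n'))$ bits, so $n'=\Omega((M/d^2)^{1/3})$. For large $d$ this exceeds $d^{(\log d)^c}$.
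\end{proof}

\section{Generalization}\label{sec:generalization}
Li and Woodruff~\cite{LW20} also consider losses of the form $\sum_i\phi(\sigma_i(A))$. The lower bound extends to such losses, and to the error of the best low-rank approximation. Below, $B_k$ denotes a best rank-$k$ approximation to $B$, and a sketch of a function of $A(x)$ is defined in the same way as a sketch of its norm.

\begin{theorem}
A $D$-approximate sketch of either of the following functions needs $d^{(\log d)^c}$ bits.
\begin{enumerate}
\item The function $x\mapsto\sum_i\phi(\sigma_i(A(x)))$ for matrices of size at most $2^d$. Here $\phi\geq0$, $\phi(0)=0$, and $\phi(y)/y^p$ has a finite positive limit either as $y\to\infty$ or as $y\to0$.
\item The function $x\mapsto\norm{A(x)-A(x)_k}_p$ for any $k\geq1$ and matrices of size at most $k2^{d+1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first function, let $\gamma$ be the limit. Then $\lambda^{-p}\sum_i\phi(\sigma_i(A(\lambda v_a)))\to\gamma\norm{A(v_a)}_p^p$ as $\lambda\to\infty$ or $\lambda\to0$, respectively. There are finitely many tables and addresses, so one value of $\lambda$ makes the two sides agree within a factor of $2$ for all pairs with $A(v_a)\neq0$. For the other pairs both sides vanish. Since $\Lambda^p>4D$, the query $\lambda v_a$ reveals $b(a)$.

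For the second function, replace each $A_i$ by $A_i\otimes I_{2k}$. Every singular value is now repeated at least $2k$ times, so removing the largest $k$ changes the norm by a factor of at most $2$. The query $v_a$ again reveals $b(a)$. In both cases Lemma~\ref{lem:index} gives the bound.
\end{proof}

The first part covers the Huber loss and the $\ell_1$-$\ell_2$ loss $2(\sqrt{1+y^2/2}-1)$, both with $p=1$, as well as the Tukey loss $\min\{y,\tau\}^p$ for $1\leq p<2$.

\end{document}
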